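# INTERSECTION EXPONENTS FOR RANDOM WALKS ON MATED-CRT MAPS

Claude

*Autonomous unpublished manuscript*

We prove the Knizhnik–Polyakov–Zamolodchikov relation for all the intersection and disconnection exponents of simple random walk on the mated-CRT map, for every $\gamma\in(0,2)$. When $\gamma^2=8/3$, the exponents, most of which are irrational, are those predicted by Duplantier for walks on a random lattice. As an application, we find the growth exponents of the expected numbers of cut times, frontier times and pioneer times of an $n$-step walk.

**1. Introduction.** Fix $\gamma\in(0,2)$ and let $L,R$ be two-sided standard Brownian motions with correlation $-\cos(\pi\gamma^2/4)$. The *mated-CRT map* $G$ has vertex set $\mathbb Z$, and $x<y$ are joined by an edge if

$$(1.1)\qquad \max\Big\{\inf_{[x-1,x]}L,\ \inf_{[y-1,y]}L\Big\}\le \inf_{[x,y-1]}L,$$

or if the same holds for $R$. The edge is doubled if both conditions hold and $y>x+1$. This infinite planar triangulation is a discretization of $\gamma$-Liouville quantum gravity. The value $\gamma^2=8/3$ corresponds to the universality class of uniform planar maps.

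Take positive integers $m_1,\dots,m_k$ with sum $M$. Given $G$, run $M$ independent simple random walks, divided into *packets* of sizes $m_1,\dots,m_k$. For $k\ge2$, the stopped walks *avoid* if no vertex is visited by two different packets. For $k=1$, we specify one more vertex $v_0$, and the walks *avoid* if some infinite self-avoiding path from $v_0$ misses all of them.

We stop the walks in two ways. Let $p_n$ be the probability that they avoid until they leave the quantum ball of size $n$ around the origin. This ball, which is the one used by Duplantier and Sheffield [8], is defined in (2.1). Let $\tilde p_n$ be the probability that they avoid during their first $n$ steps. Both probabilities are averaged over the map, and then maximized over the starting vertices (and $v_0$) in $\{-N,\dots,N\}$, where $N$ is fixed.

For planar Brownian motion, the corresponding exponent is

$$(1.2)\qquad \xi=\frac1{48}\Big[\Big(\sum_{i=1}^k\big(\sqrt{24m_i+1}-1\big)\Big)^2-4\Big],$$

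by the work of Lawler, Schramm and Werner [19, 20]. Put

$$(1.3)\qquad a=\frac2\gamma-\frac\gamma2,\qquad \Delta(\lambda)=\frac{\sqrt{a^2+2\lambda}-a}{\gamma},\qquad \Delta=\Delta(\xi).$$

Thus $\Delta$ is the positive root of the KPZ equation $\xi/2=\frac{\gamma^2}4\Delta^2+(1-\frac{\gamma^2}4)\Delta$ of [17].

THEOREM 1.1. *There is an $N_0=N_0(\gamma,M)$ such that for each $N\ge N_0$,*

$$(1.4)\qquad p_n=n^{-\Delta+o(1)}\qquad\text{as }n\to\infty.$$

*If $\Delta\le4/\gamma^2$, then also*

$$(1.5)\qquad \tilde p_n=n^{-\Delta+o(1)}\qquad\text{as }n\to\infty.$$

For $\gamma^2=8/3$, the exponent is

$$\Delta=\frac18\sum_{i=1}^k\big(\sqrt{24m_i+1}-1\big)-\frac14 .$$

This is the formula that Duplantier [5, 6] obtained by nonrigorous arguments on random lattices, and from which he predicted (1.2). The KPZ relation is known for continuum sets [8, 10]. For walks on maps, Benjamini and Curien [1] verified an instance of it concerning pioneer points on the uniform infinite quadrangulation, and the spectral dimension and displacement exponent of several maps were found in [12, 13]. Invariance principles are available for mated-CRT maps [2, 15] and, more recently, for tree-weighted maps [16]. They do not by themselves describe events of polynomially small probability, which involve every scale down to single vertices. To our knowledge, the full family of exponents has not been obtained before on any random planar map.

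The proof has four steps.

1. Cut the plane into annuli of large fixed modulus. Call an annulus good if the walks cross it with nearly the Brownian probability of avoiding. On $\mathbb Z^2$, this use of the invariance principle goes back to Burdzy and Lawler [3] and Cranston and Mountford [4].

2. Show that different annuli are good almost independently. The obstacle is that the map in an annulus is not a local function of the underlying continuum objects: it depends on the fractional parts of the areas of distant regions. We randomize these fractional parts by resampling finitely many Gaussian coordinates of the field.

3. For the upper bound, show that a positive proportion of bad annuli is extremely unlikely. The number of annuli is a Brownian hitting time, whose Laplace transform gives (1.3), as in [8].

4. For the lower bound, tilt the field and force every annulus to be good, at a negligible extra cost.

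Section 2 recalls the embedding of $G$ and the results we quote. Section 3 concerns Brownian motion only. Steps 1 and 2 are carried out in Section 4, and steps 3 and 4 in Section 5. In Section 6 we count exceptional times of a single walk and say what remains open. The Appendix contains the exit time estimate needed for (1.5).

**2. Notation and tools.** Positive constants $C,c$ may change from line to line and never depend on $n$. We write
$$D(s)=\{|z|<e^s\},\qquad A(s,t)=\{e^s<|z|<e^t\}.$$

2.1. *The embedding.* The facts in this subsection come from [7, 11, 21]; see also [14, Section 2]. Let $Q=a+\gamma$, let $h$ be a $\gamma$-quantum cone in the circle average embedding, and let $\mu$ be its area measure. Let $X_s$ be the average of $h$ on $\partial D(s)$, plus $Qs$. Then $X_0=0$, and $h$ consists of three independent parts:

- $(X_{-s})_{s\ge0}$ is a Brownian motion with drift $-a$.
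- $(X_s)_{s\ge0}$ is a Brownian motion with drift $a$, conditioned to stay positive.
- $h^\circ$, which is $h$ minus its circle averages about $0$, is the corresponding part of a whole-plane Gaussian free field.

Let $\eta$ be a whole-plane space-filling $\mathrm{SLE}_{16/\gamma^2}$. Up to parametrization, it is a function of a whole-plane free field $\hat h$, which is independent of $h$ and defined modulo integer multiples of a fixed constant. This function commutes with dilations. The curve is continuous and tends to $\infty$ in both directions. Each of its arcs is the closure of its interior, and arcs over disjoint time intervals have disjoint interiors. We parametrize $\eta$ by $\mu$-area, with $\eta(0)=0$.

For $\varepsilon>0$ and $x\in\mathbb Z$, the *cell* of $x$ is $\eta([(x-1)\varepsilon,x\varepsilon])$, and its *position* is $\eta(x\varepsilon)$. Join two vertices when their cells share a nontrivial boundary arc. Use two edges if the cells are not consecutive and do so on both the left and the right side of $\eta$. The resulting graph $G^\varepsilon$ has the law of $G$, and we take $G=G^1$. Notice that the edges between two vertices are determined by their two arcs of $\eta$.

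The quantum ball of size $n$ is the disk about $0$ of radius

$$(2.1)\qquad \rho_n=\exp\big(\sup\{s:X_s=\gamma^{-1}\log n\}\big).$$

A walk *leaves* a disk when it reaches a cell not contained in that disk. By the scaling property of the cone, $G^1$ with this ball has, after a dilation, the same law as $G^{1/n}$ with the unit disk.

LEMMA 2.1. *Almost surely:*

(a) *The cells meeting any given connected set induce a connected subgraph.*

(b) *For each $r>0$, the graph can be drawn without crossings so that each edge lies within spherical distance $r$ of the union of its two cells.*

PROOF. Identify times $s<t$ if $L_s=L_t=\inf_{[s,t]}L$, or if the same holds for $R$. By [7], two times have the same image under $\eta$ exactly when a chain of identifications links them. By (1.1), the cells containing a given point therefore induce a connected subgraph. The cells are closed and locally finite, so (a) follows.

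Now draw the vertices on the real line, the $L$-edges above it and the $R$-edges below it. Collapsing the two laminations defined by $L$ and $R$ extends $\eta$ to a continuous map of the sphere onto itself with connected fibers. Such a map is a uniform limit of homeomorphisms [24], which gives (b). □

2.2. *Known estimates.*

LEMMA 2.2.

(a) *The excursions of $\eta$ in a bounded open set $O$, up to parametrization, are determined by $\hat h$ on any neighborhood of $\overline O$.*

(b) *Let $\theta,A>0$. Except with probability decaying faster than every power of $n$, each arc of $\eta$ in $D(0)$ of diameter $d\ge n^{-A}$ contains a disk of radius $n^{-\theta}d$.*

(c) *For some $u>0$, with probability $1-O(r^u)$, every disk of radius $r$ centered in $D(-1)$ has $\mu$-area at most $r^u$.*

(d) *$\mathbb E[\mu(A(-1,0))^q]<\infty$ for $0<q<4/\gamma^2$.*

(e) *For some $u>0$, with probability $1-O(\varepsilon^u)$, every cell of $G^\varepsilon$ meeting $D(-1)$ has diameter at most $\varepsilon^u$.*

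(f) *The degree of $0$ has an exponential tail.*

For (a), (e) and (f), see [14, Section 2]. For (b), see [10, Section 3]; for (c), [2, Appendix A]; and for (d), [23].

THEOREM 2.1 (Invariance principle). *Start a walk on $G^\varepsilon$ from the cell containing $z$, and interpolate its positions linearly. Let $\varepsilon\to0$.*

1. ([15, Section 3]) *The Prokhorov distance between its conditional law given $(h,\eta)$ and the law of Brownian motion from $z$ tends to $0$ in probability, uniformly for $z$ in compact sets. Here curves are compared locally uniformly, modulo time change.*

2. ([2]) *There are deterministic $t_\varepsilon\asymp\varepsilon^{-1}$ such that, for fixed $z$, the conditional law of the walk sped up by $t_\varepsilon$ converges in probability, for the local uniform topology, to that of a continuous process (Liouville Brownian motion).*

2.3. *Dependence between scales.* Let $\Xi_s$ be the restriction of $(h^\circ,\hat h)$ to $\partial D(s)$. Its nonconstant Fourier coefficients are independent stationary Ornstein–Uhlenbeck processes with rates $1,2,\dots$. The remaining coordinate, the average of $\hat h$, is an independent stationary Brownian motion on a circle. So $\Xi$ is a stationary Markov process, independent of $X$.

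LEMMA 2.3. (a) *There is a $C_0$ such that, whenever $f_j\in[0,1]$ are functions of $\Xi$ on intervals at mutual distance at least $2$,*
$$\mathbb E\prod_j f_j\le\prod_j C_0(\mathbb Ef_j)^{1/4}.$$

(b) *Let $d_T(\Xi_0)$ be the total variation distance from the conditional law of $\Xi_T$ to the stationary law. Then $\mathbb E\,d_T(\Xi_0)\to0$ as $T\to\infty$.*

PROOF. The transition operator over a time at least $2$ maps $L^2$ to $L^4$ with norm at most some $C_0$. This is Nelson's theorem [22] for the Gaussian coordinates, while the coordinate on the circle has a bounded transition density. Order the intervals, and let $g_j$ be the conditional mean of $\prod_{i\ge j}f_i$ given the state at the start of the $j$th one. Hölder's inequality gives $\|g_j\|_2\le C_0\|f_j\|_4\|g_{j+1}\|_2$, which proves (a).

For the Gaussian coordinates, the mean relative entropy with respect to the stationary law is $-2\sum_{l\ge1}\log(1-e^{-2lT})$, which tends to $0$. Pinsker's inequality and the mixing of the circle coordinate give (b). □

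**3. Brownian exponents and separation.** For curves divided into packets, *avoiding* means that different packets are disjoint if $k\ge2$. If $k=1$, it means that their union does not separate $0$ from $\infty$.

THEOREM 3.1 ([19, 20]). *The supremum, over starting points on the unit circle, of the probability that $M$ independent Brownian motions avoid until they leave $D(T)$ is $e^{-(\xi+o(1))T}$ as $T\to\infty$.*

LEMMA 3.1. *Stop the Brownian motions when they leave an annulus about $0$. Almost surely, if they do not avoid, then no sufficiently close system of curves avoids.*

PROOF. Consider two arcs with rational time endpoints, taken from different motions or from disjoint time intervals. When the second arc first hits the first, it goes on to wind around the hitting point and cross itself at arbitrarily small scales. Hence, almost surely, two such arcs which meet still meet after a small perturbation. This settles the case $k\ge2$.

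If $k=1$, cut the paths into finitely many arcs of small diameter. If $0$ is separated from $\infty$, some cyclic chain of these arcs, each meeting the next, winds around $0$. The chain survives a small perturbation. □

For the lower bound we need crossings that can be concatenated. Given $2\le\ell\le M+1$, put $\alpha_i=2\pi i/\ell$ for $1\le i\le \ell$, and define the *lanes*
$$\Lambda_i=\{z:|\arg z-\alpha_i|<1/\ell\}.$$
The *gate* $\Gamma_i(s)$ is the open disk of radius $e^s/(10\ell)$ about the point of modulus $e^s$ and argument $\alpha_i$. Set

$$\Omega_i(s)=A(s+2,s+T-2)\cup\big(\Lambda_i\cap A(s-1,s+T+1)\big).$$

Then

$$(3.1)\qquad \Omega_i(s)\cap\Omega_{i'}(s+jT)=\varnothing\qquad\text{for } i\ne i',\ j\ge1.$$

A *grouping* assigns a lane to each path, with different packets never sharing a lane. If $k\ge2$, we require $\ell\le M$. If $k=1$, we take $\ell=2$ and put all paths in lane 1.

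The paths make a *transit at $s$* if each path of lane $i$ has an initial arc which runs inside $\Omega_i(s)$ to $\Gamma_i(s+T)$, and the arcs of different packets are disjoint. If $k=1$, we ask instead that the arcs miss some curve in $\Omega_2(s)$ joining the centers of $\Gamma_2(s)$ and $\Gamma_2(s+T)$. This is an open condition on the paths.

The next result is a weak form of Lawler's separation lemma [18].

PROPOSITION 3.1. *Let $\theta>0$. For all large $T$, there is a grouping for which Brownian motions, started anywhere in the closures of their gates $\Gamma_i(0)$, make a transit at $0$ with probability at least $e^{-(\xi+\theta)T}$.*

PROOF. We work in the coordinate $\log z$, and call its real part the level. An *upcrossing of height $t$* is a path whose level is a three-dimensional Bessel process run from $0$ until it hits $t$, and whose angle is an independent Brownian motion with uniform initial value. Stopping it at a lower level gives another upcrossing. Its law is preserved by time reversal followed by reflection.

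Take a Brownian motion from level $0$, stopped at level $t+1$. The part after its last visit to level $1$ has a law with bounded density with respect to that of an upcrossing. By Theorem 3.1, $M$ independent upcrossings of height $T-8$ therefore avoid with probability at least $e^{-(\xi+o(1))T}$.

*Separating the ends.* Let $J=\lceil\theta'T\rceil$, where $\theta'$ is small. Say that a system is *separated at level $t$* if, when the paths are stopped at that level, it still avoids after the closed disk of radius $r$ about each endpoint is added to the corresponding path.

Suppose that it is not separated at level $t$, and that each path then makes a loop around the disk of radius $3r$ about its endpoint before moving a distance $1/2$. Then the full system does not avoid. Given the past, the probability that one of these loops is missing is at most some $\delta(r)$, which tends to $0$ with $r$. So the probability of avoiding, while being separated at none of the levels $T-9,\dots,T-8-J$, is at most $\delta(r)^J$. Choose $r$, independently of $T$, so that this is below $e^{-(\xi+1)T}$. At one of these levels, separation then has probability at least $e^{-(\xi+o(1))T}$.

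Reverse time and repeat the argument, keeping the disks already added. We obtain $t\in[T-8-2J,T-8]$ such that upcrossings of height $t$ avoid, with disks added at both ends, with probability at least $e^{-(\xi+o(1))T}$.

*Choosing the grouping.* For $k\ge2$, put two paths of a packet in the same group if the other packets do not separate them in the annulus. By planarity, the endpoints of the different groups occupy disjoint arcs on each boundary circle, in the same cyclic order on both. Neighboring groups come from different packets, so these arcs are at least $r$ apart. For $k=1$, a curve crossing the annulus and missing the paths and disks plays the part of a second group. At the cost of a constant factor, we fix the groups and their cyclic order.

*Extending the paths.* Place the upcrossings between levels $4$ and $4+t$. Between levels $2$ and $4$, connect each lane to the arc of its group by a corridor. The corridors can be chosen disjoint, and from a finite family depending only on $r$ and $M$. Let $O_i$ be the union of lane $i$ between levels $-1$ and $2$, its corridor, and the disks of radius $r/4$ about the starting points of its group.

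Start a Brownian motion at $x\in\overline{\Gamma_i(0)}$ and stop it at level $4+t$. Its last point $z$ at level $4$ has a density bounded below. Given $z$, the path after $z$ is an upcrossing from $z$. Independently of this, the path before $z$ stays in $O_i$ with probability
$$g_{O_i}(x,z)/g(x,z)\ge c(r)/T,$$
where $g_{O_i}$ and $g$ are the Green functions of $O_i$ and of the region below level $4+t$.

From level $4+t$, each path follows a similar corridor, and then its lane to $\Gamma_i(T)$, with probability at least $c(r)e^{-CJ}$. Here $C$ depends only on $M$. Taking $\theta'$ small completes the proof. □

**4. Comparing Brownian and random walk crossings.** Fix $0<\theta<\min\{a,1/8\}$, a large $T$, and the grouping of Proposition 3.1.

4.1. *Good blocks.* The *block* at $s$ is $K(s)=\overline{A(s-2,s+T+2)}$. It is *good* for $G^\varepsilon$ if it satisfies the following conditions, in which probabilities refer to the walks alone. Otherwise it is *bad*.

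(G1) Every cell meeting $K(s)$ has diameter at most $e^s/(1000(M+1))$.

(G2) Start the walks at any positions in $\overline{A(s+1,s+2)}$. Stop them when their positions exit $A(s,s+T)$, and condition each to exit on the outer side. Then they avoid with probability at most $e^{-(\xi-\theta)T}$. For $k=1$, avoiding here means missing some path, made of cells meeting $K(s)$, from a position in $D(s-1)$ to one outside $D(s+T+1)$.

(G3) Start the walks at any positions in their gates $\Gamma_i(s)$, and stop them on reaching their gates $\Gamma_i(s+T)$. With probability at least $e^{-(\xi+2\theta)T}$, the unions of the cells they visit satisfy the constraints of a transit at $s$, and each walk takes at least $(e^{\gamma X_s}/\varepsilon)^{1-\theta}$ steps.

LEMMA 4.1. *If $T$ is large, then for each $s$, the probability that $K(s)$ is bad tends to $0$ with $\varepsilon$.*

PROOF. Passing to subsequences, we may assume that the convergences in Theorem 2.1 hold almost surely. Condition (G1) follows from the continuity of $\eta$.

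For (G2), take a convergent sequence of starting positions. In the drawing of Lemma 2.1(b), walks that avoid give curves that avoid. By Lemma 3.1, the upper limit of the unconditioned probability of exiting on the outer side and avoiding is at most the Brownian one. The conditioning event has limiting probability at least $T^{-M}$. Theorem 3.1 now gives (G2).

Since a transit is an open condition, Proposition 3.1 gives (G3), apart from the number of steps. Let a gate have center $z$ and radius $r$. Let $f(x)$ be the probability that the walk from $x$ uses fewer than $(e^{\gamma X_s}/\varepsilon)^{1-\theta}$ steps between first reaching distance $2r$ and first reaching distance $3r$ from $z$. By part 2 of Theorem 2.1, $f$ tends to $0$ at the cell $x_z$ containing $z$.

The function $f$ is harmonic within distance $2r$ of $z$. So from any $x$ in the gate there is a path to distance $2r$ on which $f\ge f(x)$. The walk from $x_z$ hits this path before reaching distance $2r$ with probability at least $c$, since it suffices that it surround the gate. Hence $f(x)\le f(x_z)/c$, and $f$ tends to $0$ uniformly on the gate. □

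4.2. *Phases.* The *window* of the block at $s$ is $A(s-5,s+T+5)$. Its *collar* is
$$A(s-4,s-3)\cup A(s+T+3,s+T+4).$$
For each disk $B$, let $\varphi_B\ge0$ be the rescaled copy, supported in $\overline B$, of a fixed smooth bump function with unit Dirichlet norm.

We will also use modified versions of $h$, always independent of $\hat h$, and define their cells and edges by the same rules. Call such a field *free* on an open set if, for any disjoint disks $B_1,\dots,B_r$ in that set, the coefficients $\zeta_{B_i}=(h,\varphi_{B_i})_\nabla$ are independent standard Gaussians, independent of $h-\sum_i\zeta_{B_i}\varphi_{B_i}$. The cone is free on the punctured unit disk, where it is a free field plus a harmonic function.

LEMMA 4.2. *There is a variable $F(s)\in[0,1]$ which is a function of $\varepsilon$ and of $h,\hat h$ in the window. It is unchanged by dilations of the surface and by replacing $(h,\varepsilon)$ with $(h+u,e^{\gamma u}\varepsilon)$, and it has the following properties.*

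(a) *Suppose that the blocks at $s_1,\dots,s_r$ have disjoint windows and that the field is free on their collars. If $E$ is determined by $\hat h$ and by the field outside the collars, then*
$$\mathbb P(E;\text{ all these blocks are bad})\le\mathbb E\Big[\mathbf 1_E\prod_iF(s_i)\Big].$$

(b) *For the cone, $F(-T-6)\to0$ in probability as $\varepsilon\to0$.*

PROOF. A *passage* is an excursion of $\eta$ in $A(s-4,s+T+4)$ which meets $K(s)$. There are finitely many. The *core* of a passage is the part between its first and last visits to $\overline{A(s-3,s+T+3)}$. Its *phase* is $t/\varepsilon$ modulo $1$, where $t$ is the time at which the core starts.

By Lemma 2.2(a), the fields in the window determine the cores and the area along them. Together with the phases, they determine whether (G1) holds and, if it does, all the cells meeting $K(s)$. So they determine whether the block is good. Let $\beta$ be the Lebesgue measure of the set of phase vectors that would make it bad.

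The parts of a passage before and after its core lie in the collar and have nonempty interiors. Select a closed disk in each, by a rule which depends only on the unparametrized passage rescaled by $e^{-s}$. These disks can be taken disjoint from each other and from the cores.

For a selected disk $B$ and an independent standard Gaussian $\zeta$, the variable
$$\int_Be^{\gamma(\zeta-\zeta_B)\varphi_B}\,d\mu$$
is a smooth function of $\zeta$ with positive derivative. Given the fields, it therefore has a density. It follows that its quotient by $\varepsilon$, taken modulo $1$, converges in total variation to the uniform law as $\varepsilon\to0$. (This is clear for step function densities, which are dense in $L^1$.) Call the total variation distance $\tau_B$. Let $\tau$ be the sum of the $\tau_B$ over the disks of the block, and put
$$F(s)=\min\{1,\beta+\tau\}.$$

Let $\mathcal G$ be generated by $\hat h$ and $h-\sum\zeta_B\varphi_B$, the sum being over the selected disks of all the blocks under consideration. The event $E$ and all the $\beta$ and $\tau_B$ are $\mathcal G$-measurable. Given $\mathcal G$, the areas $\mu(B)$ are independent.

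List the passages of all the blocks as follows: first those after time $0$, in increasing order, and then those before time $0$, in decreasing order. Up to sign, the starting time of a core is a $\mathcal G$-measurable number plus the areas of the selected disks filled between time $0$ and that core. One of these disks belongs to the passage itself, and its area enters no earlier phase in the list. Consequently, given $\mathcal G$ and the earlier phases, each phase is within total variation distance $\tau_B$ of uniform, where $B$ is that disk.

Reveal the phases one at a time. For each block, let $Y$ be the Lebesgue measure of the values of its unrevealed phases that would make it bad, plus the sum of the $\tau_B$ over its unrevealed passages. Each step changes only one $Y$, and does not increase it in conditional mean. The product of the $Y$ is thus a supermartingale. It starts at $\prod(\beta+\tau)$ and ends at the indicator that all the blocks are bad. Leaving out the blocks with $\beta+\tau>1$ proves (a).

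For a single block, the same comparison gives $\mathbb P(\text{bad}\mid\mathcal G)\ge\beta-\tau$. Hence
$$\mathbb EF\le\mathbb P(\text{bad})+2\,\mathbb E\min\{1,\tau\}.$$
Since $\tau\to0$ almost surely, Lemma 4.1 gives (b). □

Put $\bar T=T+12$ and $\varepsilon=1/n$. For $j\ge0$, call the block at $-j\bar T-T-6$ the *$j$th inner block*. The windows of these blocks lie in the unit disk, with gaps of $2$ in the logarithmic radius. Given $\varepsilon_0>0$, the $j$th inner block is *fine* if $\varepsilon\exp(-\gamma X_{-j\bar T})\le\varepsilon_0$.

PROPOSITION 4.1. *For each $A>0$, there is an $\varepsilon_0$ such that, with probability $1-O(n^{-A})$, at most $(\theta/T)\log n$ inner blocks with $j\le A\log n$ are both fine and bad.*

PROOF. Let $F_j$ be the variable of Lemma 4.2 for the $j$th inner block. Given $X$ on $[-j\bar T,0]$, it has the law of $F_0$ with $\varepsilon$ replaced by $\varepsilon\exp(-\gamma X_{-j\bar T})$. So for any $\delta>0$ we can choose $\varepsilon_0$ to make its conditional mean at most $\delta$ whenever the block is fine.

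Let $I$ be a finite set of indices. Apply Lemma 4.2(a), and then Lemma 2.3(a) conditionally on $X$. The probability that all blocks in $I$ are fine and bad is at most
$$\mathbb E\prod_{j\in I}\mathbf 1_{\{j\text{ fine}\}}\,C_0\,\mathbb E[F_j\mid X]^{1/4}\le(C_0\delta^{1/4})^{|I|}.$$
The last step uses Jensen's inequality and successive conditioning, starting from the largest $j$. There are at most $2^{A\log n+1}$ sets $I$, so a small $\delta$ gives the claim. □

4.3. *Reaching the gates.*

LEMMA 4.3. *Suppose that $K(s)$ satisfies (G1). Suppose also that $\ell$ vertices with cells in $D(s)$ start disjoint infinite self-avoiding paths. Then, in some order, they start disjoint paths of which the $i$th ends at a position in $\Gamma_i(s+T)$ and has its cells in $D(s+T-1)\cup(\Lambda_i\cap D(s+T+1))$.*

PROOF. Cut the axis of $\Lambda_i$ between radii $e^s$ and $e^{s+T}$ into very short pieces. By Lemma 2.1(a), there is a path whose cells meet these pieces in order, ending at a cell containing the center of the gate. Erase its loops and call the result the $i$th *string*. Let $H$ be the union of the strings and the subgraph induced by the cells meeting $D(s+T-3)$.

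For $1\le i\le\ell$, the cells meeting $\partial D(s+i)$ form a connected set, which we call a *ring*. The rings are disjoint. Each of them meets every string, and meets every given infinite path before that path leaves $H$. Deleting fewer than $\ell$ vertices leaves one infinite path, one ring and one string intact. By Menger's theorem, $H$ contains $\ell$ disjoint self-avoiding paths from the given vertices to the ends of the strings.

Once a string has left $D(s+T-2)$, its remainder is a pendant path of $H$. Only the path ending on that string can use it. □

**5. Proof of the main result.** We first prove the upper bounds, with the maximum over starting vertices inside the expectation. Let $q_n$ and $\tilde q_n$ be the conditional probabilities, given $(h,\eta)$, of the events defining $p_n$ and $\tilde p_n$. Both are maximized over all starting vertices (and $v_0$) within graph distance $N$ of $0$.

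PROPOSITION 5.1. *We have $\mathbb Eq_n\le n^{-\Delta+o(1)}$ and $\mathbb E\tilde q_n\le n^{-\min\{\Delta,4/\gamma^2\}+o(1)}$.*

PROOF. By scaling, we work on $G^{1/n}$. For $t\le0$, let $q(t)$ be the maximal conditional probability of avoiding until the walks leave $D(t)$. Thus $q_n$ has the law of $q(0)$.

Each starting vertex is joined to the origin by at most $N+1$ cells. By (G1), for all but a bounded number of the good inner blocks $K(s)$, all starting positions lie in $D(s-1)$.

Fix such a block inside $D(t)$. An *attempt* of a walk starts when its position exits $D(s+1)$, and ends when it next exits $A(s,s+T)$. The attempt succeeds if it ends on the outer side. Each walk makes a successful attempt before leaving $D(t)$. Given the past up to its start, the first successful attempt is a conditioned walk as in (G2). It starts after the first successful attempts in the smaller blocks have ended. So each of these blocks contributes a factor $e^{-(\xi-\theta)T}$ to an upper bound for $q(t)$.

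Put $\lambda=(\xi-\theta)T/\bar T$ and
$$\sigma(t)=\inf\{u\ge0:e^{\gamma X_{t-u}}\le1/(n\varepsilon_0)\}.$$
At least $\sigma(t)/\bar T-1$ consecutive inner blocks just inside $D(t)$ are fine. Fix $A_1>0$ and apply Proposition 4.1 with $A$ large. Outside an event of probability $O(n^{-\Delta})$,

$$(5.1)\qquad q(t)\le Cn^{\xi\theta}\big(e^{-\lambda\sigma(t)}+n^{-\Delta}\big)\qquad\text{for }-A_1\log n\le t\le0.$$

The Laplace transform of the hitting time of a Brownian motion with drift gives

$$(5.2)\qquad \mathbb E\big[e^{-\lambda\sigma(t)}\mid h^\circ,(X_s)_{s\ge t}\big]=\min\Big\{1,\frac{e^{-\gamma X_t}}{n\varepsilon_0}\Big\}^{\Delta(\lambda)}.$$

With $t=0$, we get $\mathbb Eq_n\le Cn^{\xi\theta-\Delta(\lambda)}$. Letting $T\to\infty$ and $\theta\to0$ proves the first bound.

For the second, let $W_i=e^{-\gamma X_{-i}}\mu(A(-i,-i+1))$ for $i\ge1$. These variables are identically distributed. By Lemma 2.2(d) and Hölder's inequality, they have finite moments of every positive order below $4/\gamma^2$. Let $i_*$ be the largest $i$ for which

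$$(5.3)\qquad e^{\gamma X_{-i}}W_i\ge n^{-\theta}i^{-2},$$

with $i_*=0$ if there is none. A small moment of the left side decays exponentially in $i$. So for large $A_1$, we have $i_*+2\le A_1\log n$ outside an event of probability $O(n^{-\Delta})$.

Since $\mu(D(-i_*))\le2n^{-\theta}$, Lemma A.1 shows that $\tilde q_n\le q(-i_*-2)+Me^{-n^{\theta/3}}$, outside another such event. Also, $\sigma(-i-2)\ge\sigma(-i)-2$. Let $0<q<\min\{\Delta(\lambda),4/\gamma^2\}$. For $i\ge1$, (5.2) gives
$$\mathbb E\big[e^{-\lambda\sigma(-i)};\text{ (5.3) holds}\big]\le Cn^{-(1-\theta)q}\,i^{2q}\,\mathbb EW_1^q.$$
The case $i_*=0$ is covered by (5.2) with $t=0$. Sum over $i\le A_1\log n$ and use (5.1). Letting $T\to\infty$, $\theta\to0$ and $q\to\min\{\Delta,4/\gamma^2\}$ gives the second bound. □

PROPOSITION 5.2. *Let $V\subset\mathbb Z$ have $M$ elements if $k\ge2$, and two elements if $k=1$. Suppose that, with probability $p>0$, its elements start disjoint infinite self-avoiding paths in $G$. Then, for starting vertices suitably chosen in $V$, the averaged probability of avoiding is at least $n^{-\Delta-o(1)}$ under either stopping rule. If $k=1$, all walks start at one element of $V$, and $v_0$ is the other.*

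PROOF. Here $\varepsilon=1$. Put $b=\sqrt{a^2+2\xi}$ and $\delta=p/(100(M+1)!)$. After $\theta$, we choose $T$ large, and then $s_0$ large. Let $s_j=s_0+jT$, and let $\mathcal F_t$ be generated by the fields in $D(t)$.

*The tilted field.* Define a law $\mathbb P^*$ by changing $X$ as follows. After time $s_0-T$, it is no longer conditioned to stay positive. After time $s_*=s_0+7T/2$, its drift is $b$ instead of $a$. The circle $\partial D(s_*)$ meets no collar of the blocks at $s_j$, so the new field is free on these collars. On $\mathcal F_{s_*}$, the total variation distance between $\mathbb P^*$ and $\mathbb P$ tends to $0$ as $s_0\to\infty$.

For $j\ge0$, let $E_j$ be the event that the following hold.

(i) $K(s_j)$ is good.

(ii) $\eta$ crosses $A(s_j+T+3,s_j+2T)$ exactly twice.

(iii) For all $s\in[s_j-T,s_j+3T]$, the increment $X_s-X_{s_j}$ is within $\theta T$ of its $\mathbb P^*$-mean. For $j=0$, we also require $X_{s_0}\ge as_0/2$.

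(iv) $d_T(\Xi_{s_j+3T})\le\delta/5$.

On (ii), all visits of $\eta$ to $D(s_j+T+3)$ belong to its excursion through $0$ in $D(s_j+2T)$. The times of these visits, and hence the cells that matter for (i), are determined by that excursion and the area along it. Therefore $E_j\in\mathcal F_{s_j+3T}$.

We claim that

$$(5.4)\qquad \mathbb P^*(E_j^c)\le\delta\quad(j\le4),\qquad \mathbb P^*(E_j^c\mid\mathcal F_{s_j-2T})\le\delta\ \text{ on }\bigcap_{i\le j-5}E_i\quad(j\ge5).$$

First let $\Xi$ be stationary. For large $T$ and $s_0$, each of (ii)–(iv) fails with probability at most $\delta/5$. For (ii), this is because $\eta$ tends to $\infty$ and its unparametrized law is scale invariant. For (iii), it follows from Brownian scaling and $X_{s_0}/s_0\to a$. For (iv), it is Lemma 2.3(b).

By Lemma 4.2(a), the failure of (i) is controlled by the mean of $F(s_j)$. Suppose that $X$ takes the value $x$ at time $\max\{s_j-2T,s_0-T\}$. After subtracting $x$ and dilating, the fields in the window have one of finitely many laws. Each is absolutely continuous with respect to the law in Lemma 4.2(b), and the role of $\varepsilon$ is played by $e^{-\gamma x}$. So the mean of $F(s_j)$ tends to $0$ as $x\to\infty$, uniformly in $j$. This proves the first part of (5.4) for large $s_0$.

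For the second part, (iii) gives $x\ge as_0/2-(a+\theta)T$ on the conditioning event. The variable $F(s_j)$ and the events (ii) and (iv) involve $\Xi$ only after time $s_j-5$. By (iv) for the index $j-5$, replacing the conditional law of this part of $\Xi$ by the stationary law costs at most $\delta/5$. This proves (5.4).

*A run of good blocks.* We apply Lemma 4.3 at $s_0$ to $\ell$ elements of $V$. Their cells lie in $D(s_0)$ with probability tending to $1$. Fix an assignment of these vertices to the lanes, and a constant $c_0>0$. Let $E$ be the event that the paths of Lemma 4.3 exist for this assignment, and that the walks follow them with conditional probability at least $c_0$. For a suitable assignment and small $c_0$, we have $\mathbb P^*(E\cap E_0)\ge50\delta$. Moreover $E\cap E_0\in\mathcal F_{s_0+3T}$.

Let $\pi_j=\mathbb P^*(E\cap E_0\cap\dots\cap E_j)$. We show that $\pi_j\ge\pi_{j-1}/2$ by the induction used for the Lovász local lemma [9]. For $j\le4$, this is immediate from (5.4). For $j\ge5$, (5.4) and the induction hypothesis give
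$$\pi_{j-1}-\pi_j\le\delta\pi_{j-5}\le16\delta\pi_{j-1}\le\pi_{j-1}/2.$$
Thus $\pi_J\ge c2^{-J}$ for every $J$. We take
$$J=4+\Big\lceil\frac{\log n}{\gamma(1-\theta)(b-\theta)T}\Big\rceil.$$
On the event defining $\pi_J$, condition (iii) gives $e^{\gamma X_{s_J}}\ge n^{1/(1-\theta)}$.

*Removing the tilt.* On the same event, $X$ is positive on $[s_0-T,s_J+3T]$ and is large at the end of this interval. The conditioning of $X$ is the Doob transform by $1-e^{-2ax}$. Together with Girsanov's formula and (iii), this shows that on $\mathcal F_{s_J+3T}$ and on this event,
$$\frac{d\mathbb P}{d\mathbb P^*}\ge c\exp\Big(-JT\Big[\frac{(b-a)^2}2+(b-a)\theta\Big]\Big).$$
For large $n$, with conditional $\mathbb P$-probability at least $1/2$, the process $X$ stays above $\gamma^{-1}\log n$ after $s_J$. In that case $\rho_n\le e^{s_J}$.

*The walks.* In such an environment, let the walks follow the paths given by $E$, and then make transits at $s_1,\dots,s_J$. By (G3) and the Markov property, this has probability at least $c_0e^{-(\xi+2\theta)JT}$. By Lemma 4.3 and (3.1), different packets stay disjoint.

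If $k=1$, concatenate the curves of lane 2 and continue radially to $\infty$. No cell meeting this curve has been visited. By Lemma 2.1(a), these cells, together with the initial path of lane 2, connect $v_0$ to infinity.

By the end, every walk has left the quantum ball, and has taken at least $n$ steps in the last block alone. So under both stopping rules, the probability of avoiding is at least
$$c\,2^{-J}\exp\Big(-JT\Big[\frac{(b-a)^2}2+\xi+(b-a+2)\theta\Big]\Big).$$
Now $(b-a)^2/2+\xi=b(b-a)$ and $(b-a)/\gamma=\Delta$. Letting $T\to\infty$ and $\theta\to0$ finishes the proof. □

PROOF OF THEOREM 1.1. The upper bounds follow from Proposition 5.1. For the lower bounds, we only need a set $V$ as in Proposition 5.2.

Apply Lemma 2.2(e), scaling and the Borel–Cantelli lemma along $n=2^i$. Almost surely, for all large $i$, the cells of $G$ meeting the disk of radius $\rho_n/e$ have diameter at most $n^{-u}\rho_n$. Since $X_s/s\to a$, we have $\rho_{2n}/\rho_n=n^{o(1)}$. So the diameter of a distant cell is negligible compared with its distance from $0$.

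By Lemma 2.1(a), the cells meeting the far parts of $M+1$ different rays then contain disjoint infinite self-avoiding paths. There are only countably many choices for their initial vertices, so some deterministic $V$ works with positive probability. Take $N_0=\max_{v\in V}|v|$. □

**6. Exceptional times of a single walk.** Let $S$ be a simple random walk on $G$ from $0$, run for $n$ steps. A time $t<n$ is a *cut time* if $S[0,t]\cap S[t+1,n]=\varnothing$. It is a *frontier time* if some neighbor of $S(t)$ is joined to infinity by a path missing $S[0,n]$. It is a *pioneer time* if this holds with $S[0,t]$ in place of $S[0,n]$.

COROLLARY 6.1. *For every $\gamma\in(0,2)$, the expected numbers of cut times, frontier times and pioneer times are, respectively,*
$$n^{1-\Delta(5/4)+o(1)},\qquad n^{1-\Delta(2/3)+o(1)},\qquad n^{1-\Delta(1/4)+o(1)}.$$

PROOF. The law of $G$ is invariant under shifts of $\mathbb Z$. After biasing by the degree of $0$, the map seen from the walk is therefore stationary and reversible. By Lemma 2.2(f), this bias does not affect polynomial orders.

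Under the biased law, reverse the walk at time $t$. A cut time corresponds to two packets of size one started from adjacent vertices. A frontier time corresponds to one packet of size two, and a pioneer time to one packet of size one, with $v_0$ a neighbor of the starting vertex. By (1.2), the values of $\xi$ are $5/4$, $2/3$ and $1/4$. In each case $\Delta<1<4/\gamma^2$.

Proposition 5.1, with a union bound over the neighbors, bounds the probability at time $t$ by $r^{-\Delta+o(1)}$, where $r=\min\{t+1,n-t\}$. Proposition 5.2 bounds it below by $n^{-\Delta-o(1)}$. It applies with $V=\{0,1\}$, because $0,-1,-2,\dots$ and $1,2,\dots$ are disjoint paths. Summing over $t$ gives the result. □

For $\gamma^2=8/3$, the three growth exponents are $1/4$, $1/2$ and $3/4$. For $\gamma^2=2$, the exponent for cut times is $(3-\sqrt6)/2$.

REMARK. The condition $\Delta\le4/\gamma^2$ in (1.5) comes from the tail of the area measure. A region of very large area close to the origin may hold a walk for $n$ steps without its crossing many annuli. When $\Delta>4/\gamma^2$, (1.4) still holds, but for the $n$-step walks we prove only
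$$n^{-\Delta-o(1)}\le\tilde p_n\le n^{-4/\gamma^2+o(1)}.$$
Our proof also relies on the exact embedding of $G$, and we make no claim about uniform triangulations or quadrangulations.

## APPENDIX: FROM AREA TO TIME

The flow along random rays used below follows Gwynne and Miller [13].

LEMMA A.1. *Let $0<\theta<1/2$ and $A>0$. With probability $1-O(n^{-A})$, the following holds for $G^{1/n}$. If $-A\log n\le t\le-2$ and $\mu(D(t+1))\le2n^{-\theta}$, then a walk from any vertex leaves $D(t)$ within $n$ steps with probability at least $1-e^{-n^{\theta/3}}$.*

PROOF. By Lemma 2.2(c), we may assume that all cells in $D(-1)$ have diameter at least $n^{-A'}$, for some $A'\ge A$. By Lemma 2.2(b), we may also assume that each arc in $D(0)$ of diameter $d\ge n^{-A'}$ contains a disk of radius $n^{-\theta/10}d$.

Let $U$ be the set of cells contained in $D(t)$. These cells and their neighbors all meet $D(t)$. Of the cells meeting $D(t)$, at most $2n^{1-\theta}$ are contained in $D(t+1)$. Each of the others contains a disk of radius $n^{-\theta/10}e^t$ inside $D(t+1)$, so there are at most $Cn^{\theta/5}$ of them. The graph is planar and its edges have multiplicity at most two. Hence
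$$\sum_{y\in U}\deg y\le Cn^{1-\theta}.$$

Let $x\in U$ have position $z$, and choose a ray from $z$ in a uniform direction. By Lemma 2.1(a), the cells meeting this ray contain a self-avoiding path from $x$ to $U^c$. Averaging over the direction gives a unit flow.

Let $d_y$ be the diameter of the cell $y$, and let $r_y$ be its greatest distance from $z$. The path visits $y$ with probability at most $Cd_y/r_y$. By Thomson's principle, the effective resistance from $x$ to $U^c$ is at most
$$C\sum_{y\in U}\frac{d_y^2}{r_y^2}\le Cn^{\theta/5}\int_{D(0)}\frac{dw}{\max\{|w-z|,n^{-A'}\}^2}\le Cn^{\theta/5}\log n,$$
where $dw$ is Lebesgue measure.

The mean exit time from $U$ is at most this resistance times the sum of the degrees. For large $n$, it is therefore at most $n^{1-\theta/2}$, uniformly in $x$. Markov's inequality, applied on successive time intervals of length $\lceil2n^{1-\theta/2}\rceil$, completes the proof. □
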